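\documentclass{amsart}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}

\allowdisplaybreaks[4]

\begin{document}

\title[Robin eigenvalue of perforated convex bodies]{Balls and shells maximize the Robin eigenvalue of perforated convex bodies in~$\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\RR^3$ be a convex body from which arbitrary cavities have been removed, and let $\Lambda(\Omega,\alpha)$ be the lowest eigenvalue of the Laplacian in $\Omega$ with the boundary condition $\partial_\nu v=\alpha v$. We prove that, for every $\alpha>0$, this eigenvalue does not exceed that of the concentric spherical shell with the same outer volume and the same cavity volume, and that equality holds only for the shell. Hence the maximizers at fixed volume in this class are balls or shells for all couplings, as conjectured by Antunes, Freitas and Krej\v{c}i\v{r}\'ik. The case without cavities is Bareket's conjecture for three-dimensional convex domains. The test function is built from a capillary problem in the cavities and a transport problem on the outer boundary.
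\end{abstract}

\subjclass[2020]{Primary: 35P15, 49Q10, 49R05, 52A40}
\keywords{Eigenvalue, Robin boundary condition, isoperimetric inequality, spherical shell}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^3$ be a bounded connected Lipschitz open set, and let $\sigma$ denote the two-dimensional Hausdorff measure. For $\alpha>0$ put
\[
\Lambda(\Omega,\alpha):=\inf_{v\in H^1(\Omega),\,v\not\equiv0}\Big(\int_\Omega|\nabla v|^2\,\dd x-\alpha\int_{\partial\Omega}v^2\,\dd\sigma\Big)\Big/\int_\Omega v^2\,\dd x.
\]
We call $\Omega$ a \emph{perforated convex body} if $\Omega=K\setminus\overline H$, where $K$ is open and convex and $H$ is a Lipschitz open set with $\overline H\subset K$. The set $H$ may be empty, and nothing is assumed about the number, shape or topology of its components. We write $B_R$ for the open ball of radius $R$ centered at the origin, $A_{r,R}:=B_R\setminus\overline{B_r}$ and $A_{0,R}:=B_R$. Our main result is as follows.

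\begin{theorem}\label{thm1}
Let $\Omega=K\setminus\overline H$ be a perforated convex body, and define $r$ and $R$ by $|B_r|=|H|$ and $|B_R|=|K|$. Then
\[
\Lambda(\Omega,\alpha)\le\Lambda(A_{r,R},\alpha)\quad\text{for all }\alpha>0.
\]
If equality holds for some $\alpha$, then $\Omega$ is a translate of $A_{r,R}$.
\end{theorem}

At fixed volume, $\Lambda(A_{r,R},\alpha)$ is upper semicontinuous in $r\ge0$, and a constant test function shows that it tends to $-\infty$ as $r\to\infty$. So it attains its maximum, and we obtain:

\begin{corol}\label{corol2}
For every $\alpha>0$, the maximum of $\Lambda(\cdot,\alpha)$ over the perforated convex bodies of given volume is attained, and each maximizer is a ball or a concentric spherical shell. Among the convex domains of given volume in $\RR^3$ the ball is the only maximizer.
\end{corol}

The number $\Lambda(\Omega,\alpha)$ is the lowest eigenvalue of the problem $-\Delta v=\Lambda v$ in $\Omega$, $\partial_\nu v=\alpha v$ on $\partial\Omega$, where $\nu$ is the outer unit normal. For large $\alpha$ its leading term $-\alpha^2$ is common to all $C^1$ domains, and for smoother domains the next term is given by the maximal mean curvature; see \cite{pank,kp}, where the $p$-Laplacian is treated as well. Bareket \cite{bar} conjectured in 1977 that the ball maximizes $\Lambda$ at fixed volume. Freitas and Krej\v{c}i\v{r}\'ik \cite{fk} disproved this by showing that shells do better for large $\alpha$, and two questions remained. The first is whether the maximizer is always a ball or a shell, as conjectured on numerical grounds in \cite{afk}. The second is whether Bareket's inequality survives for convex domains, see \cite{krej}.

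The ball is known to be optimal for small $\alpha$, by \cite{gkp} for convex domains and by \cite{nine} for general ones. In the plane, the exact range of $\alpha$ in which the disk is optimal was found in \cite{dsz} with computer assistance. If the surface area is fixed in place of the volume, the ball is optimal for all $\alpha$ \cite{bfnt,nine}. Corollary~\ref{corol2} answers the second question in $\RR^3$, and it answers the first one for all domains in $\RR^3$ whose outer boundary is convex. We do not settle the first question for a non-convex outer boundary. For such domains we prove in Section~\ref{secmore} a sharp comparison with shells in which the outer area replaces the outer volume.

As in Hersch's work on doubly connected membranes \cite{hersch}, we split the ground state of the shell along the sphere where its gradient vanishes, and we transplant the two parts separately. The condition $v\ge1$, which lets us put them together again, also appears in \cite{dsz}. Plain parallel coordinates fail for both parts: the neighborhoods of a non-convex cavity may grow too fast, and for the outer boundary they see the area and not the volume. For the cavities we use the distance to a sublevel set of a capillary surface, combined with a contact argument in the manner of Cabr\'e \cite{cabre}. For the outer boundary we use the distance to an auxiliary convex body, selected by a variational problem similar to the one for moment measures \cite{ck}. The volume then enters through the Blaschke--Santal\'o inequality.

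\section{Proof of Theorem~\ref{thm1}}

\subsection{Reduction to two estimates}\label{ssred}
For $s\ge0$ consider the function
\[
u(t)=u_s(t):=\frac{s\cosh(t-s)+\sinh(t-s)}{t},\qquad t>0.
\]
It solves $u''+2u'/t=u$ and takes its minimal value $1$ at $t=s$. Put
\[
z:=u'/u,\quad y:=uu',\quad \mu:=u^2z',\quad \omega:=u'^2+u^2-1,\quad q:=u^2-u'^2-1.
\]
The following identities are checked by differentiation and will be used without comment:
\begin{gather*}
z'=1-z^2-2z/t,\qquad y'=2zy+\mu,\qquad q+1=\mu+2y/t,\qquad tq'=4u'^2,\\
(t^2y)'=t^2(\omega+1),\quad (t^2q)'=2t\omega,\quad t^2\mu=u^2+s^2-1,\quad t\mu'=2(y/t-\mu).
\end{gather*}
In particular, $z'>0$ and $u''>0$. For $t>s$ we have $0<z<1$ and $z\le t/3$.

Since $\Lambda(\ell\Omega,\alpha/\ell)=\ell^{-2}\Lambda(\Omega,\alpha)$, we may assume that $\Lambda(A_{r,R},\alpha)=-1$. The ground state of $A_{r,R}$ is then $u_s(|x|)$ for some $s$, and $z(R)=\alpha<1$. If $r=0$, then $s=0$; otherwise $r<s<R$ and $z(r)=-\alpha$. For a function $v\ge1$ denote $E[v]:=|\nabla v|^2+v^2-1\ge0$.

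\begin{prop}\label{propin}
There is a Lipschitz function $v_-\ge1$ on $\RR^3$ with
\[
\alpha\int_{\partial H}v_-^2\,\dd\sigma-\int_{\RR^3\setminus H}E[v_-]\,\dd x\ge|B_s|-|B_r|.
\]
\end{prop}

\begin{prop}\label{propout}
There is a Lipschitz function $v_+\ge1$ on $\overline K$ with
\[
\alpha\int_{\partial K}v_+^2\,\dd\sigma-\int_{K}E[v_+]\,\dd x\ge|B_R|-|B_s|.
\]
\end{prop}

The function $v:=\max(v_+,v_-)$ satisfies $E[v]\le E[v_+]+E[v_-]$. Hence
\begin{equation}\label{eqsum}
\int_\Omega\big(|\nabla v|^2+v^2\big)\dd x-\alpha\int_{\partial\Omega}v^2\,\dd\sigma\le|\Omega|-\big(|B_R|-|B_r|\big)=0,
\end{equation}
which gives $\Lambda(\Omega,\alpha)\le-1$. It remains to prove the two propositions and to discuss equality.

\subsection{The cavities}
If $H$ is empty, take $v_-=1$. Otherwise put $d:=s-r$ and $\kappa:=(s^3-r^3)/r^3$, and for $\ell\in[0,d]$ write
\[
U(\ell):=\alpha\big(u(r+\ell)^2-1\big),\qquad \widehat\omega(\ell):=\omega(r+\ell).
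\]
Both functions decrease and vanish at $d$. The next lemma is proved at the end of this subsection.

\begin{lemma}\label{lemin}
There is $\gamma\ge\max(3/r,\kappa/\alpha)$ with $\int_0^d\widehat\omega(\ell)(1+\gamma\ell/3)^2\dd\ell=U(0)$. The solution of $\Phi'=-\widehat\omega-\gamma\Phi$, $\Phi(0)=U(0)$, satisfies $\Phi\le U$ on $[0,d]$.
\end{lemma}

We will construct uniformly Lipschitz functions, equal to $1$ outside a fixed ball, which satisfy the inequality of Proposition~\ref{propin} up to an arbitrarily small error. This suffices, by the Arzel\`a--Ascoli theorem and lower semicontinuity. For the same reason we may assume that $H$ is smooth: it is an $L^1$ limit of uniformly bounded smooth sets of the same volume whose surface measures converge weakly to that of $H$.

Let $\varepsilon\in(0,1)$ and $\beta:=1-\varepsilon$. The capillary problem
\[
\nabla\cdot Z=\varepsilon\varphi\ \text{ in }H,\qquad Z\cdot\nu=\beta\ \text{ on }\partial H,\qquad Z:=\frac{\nabla\varphi}{\sqrt{1+|\nabla\varphi|^2}},
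\]
has a solution $\varphi\in C^2(\overline H)$, since $H$ is smooth, $\varepsilon>0$ and $|\beta|<1$, see \cite{gerh}. Put $\psi:=\varepsilon\varphi$ and $\zeta:=(3\beta/r-\psi)_+$. The divergence theorem and the isoperimetric inequality give
\[
\int_H\psi\zeta\,\dd x\ge\beta\int_{\partial H}\zeta\,\dd\sigma+\int_H|\nabla\zeta|\,\dd x-\varepsilon|H|\ge\frac{3\beta}{r}\int_H\zeta\,\dd x-\varepsilon|H|.
\]
Thus $\int_H\zeta^2\dd x\le\varepsilon|H|$, and
\begin{equation}\label{eqlow}
\int_H(3/r-\psi)_+\,\dd x=o(1)\quad\text{as }\varepsilon\to0.
\end{equation}
By the pigeonhole principle there is $\gamma'\in[\gamma,\gamma+\sqrt\varepsilon]$ such that the set $\{\gamma'<\psi\le\gamma'+\varepsilon d\}$ has volume $O(\sqrt\varepsilon)$. Define
\[
G:=\{x\in\overline H:\psi(x)\le\gamma'\},\qquad G_\ell:=\{\dist(\cdot,G)<\ell\},
\]
and $v_-:=u\big(\min(r+\dist(\cdot,G),s)\big)$, with $v_-=1$ if $G$ is empty. We claim that
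\begin{equation}\label{eqabp}
|G_\ell|\le\int_G(1+\ell\psi/3)_+^3\,\dd x+o(1)\quad\text{for each }\ell\in(0,d),
\end{equation}
with an error that is bounded uniformly in $\ell$.

Let $p\in G_\ell$, and let $x$ minimize $\varphi(x)-\sqrt{\ell^2-|x-p|^2}$ over the points of $\overline H$ with $|x-p|\le\ell$. Comparison with a point of $G$ gives $\psi(x)\le\gamma'+\varepsilon d$. The square root has infinite slope at $|x-p|=\ell$, so $|x-p|<\ell$ unless $x\in\partial H$ and $p=x+\ell\nu(x)$. If $x\in\partial H$, the first order condition gives $(p-x)\cdot\nu(x)\ge\beta\ell$. Then $p$ lies within distance $\ell\sqrt{2\varepsilon}$ of the compact null set $\{x+\ell\nu(x):x\in\partial H\}$, and such points fill a volume $o(1)$. If $x\in H$, then $p=x+\ell Z(x)$. Moreover $DZ=P\,D^2\varphi$, where $P>0$ is the Hessian of $\sqrt{1+|\xi|^2}$ at $\xi=\nabla\varphi$, and the second order condition reads $P^{-1}+\ell D^2\varphi\ge0$. So $I+\ell DZ(x)$ has non-negative eigenvalues, and its determinant is at most $(1+\ell\psi(x)/3)^3$. The area formula now gives \eqref{eqabp}.

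Next, put $n(\ell):=\sigma(\partial H\cap G_\ell)$ and $a(\ell):=\sigma\big(H\cap\{\dist(\cdot,G)=\ell\}\big)$. As $|Z|\le1$, integration of $\nabla\cdot Z$ over $H\cap G_\ell$ shows that for a.e.\ $\ell$
\[
n(\ell)+a(\ell)\ge\int_G\psi\,\dd x+\gamma\int_0^\ell a .
\]
Let $d_0\le d$ be the first zero of $\Phi$. Since $n$ is non-decreasing and $\Phi\le U$,
\[
\int_0^d|U'|\,n\,\dd\ell\ge\int_0^{d_0}|\Phi'|\,n\,\dd\ell\ge U(0)\int_G\psi\,\dd x-\int_0^{d_0}\widehat\omega\,a\,\dd\ell .
\]
We also have $\sigma(\partial H)\ge\int_H\psi\,\dd x$ and
\begin{align*}
\alpha\int_{\partial H}v_-^2\,\dd\sigma&=\alpha\,\sigma(\partial H)+\int_0^d|U'|\,n\,\dd\ell,\\
\int_{\RR^3\setminus H}E[v_-]\,\dd x&=\int_0^d|\widehat\omega'|\,\big(|G_\ell|-|G|\big)\dd\ell-\int_0^d\widehat\omega\,a\,\dd\ell.
\end{align*}
Together with \eqref{eqabp}, this bounds the difference of the two left-hand sides from below by $\int_G\Xi(\psi)\,\dd x+\alpha\gamma|H\setminus G|-o(1)$, where
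\[
\Xi(\psi):=\big(\alpha+U(0)\big)\psi-\int_0^d|\widehat\omega'(\ell)|\,\big((1+\ell\psi/3)_+^3-1\big)\dd\ell .
\]
The function $\Xi$ is concave, and it is Lipschitz on $(-\infty,\gamma+1]$. Integration by parts gives $\Xi(3/r)=\kappa$ and $\Xi(\gamma)=\alpha\gamma\ge\kappa$, so $\Xi\ge\kappa$ on $[3/r,\gamma]$. By \eqref{eqlow}, our lower bound is at least $\kappa|H|-o(1)=|B_s|-|B_r|-o(1)$. This proves Proposition~\ref{propin}.

\begin{proof}[Proof of Lemma~\ref{lemin}]
Write $t=r+\ell\in[r,s]$, so that $-\alpha\le z\le0$. Let $I:=-t^2q$. Then $I'=-2t\omega$ and $0\le I\le t^2$. The function $u^2-1+s^2-t^2-2t|z|$ vanishes at $s$ and has derivative $2|z|(1-u^2)-2tz^2\le0$, so it is non-negative. Hence
\[
I=2t|z|u^2-(u^2-1)-(s^2-t^2)\le2t|z|(u^2-1)\le\alpha t\omega=-\tfrac\alpha2I',
\]
where we used $q\le0$. Thus $I\le r^2e^{-2\ell/\alpha}$, and integration by parts gives
\[
\int_r^s2t\omega\ell\,\dd t\le\tfrac12\alpha r^2,\qquad\int_r^s\omega\ell^2\,\dd t\le\tfrac14\alpha^2r .
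\]
Put $\delta:=(\alpha r^2)^{-1}\int_r^sz^2t^2\dd t$. From $(t^2z)'=t^2(1-z^2)$ we get $\kappa/\alpha=3(1+\delta)/r$ and $t^2|z|\le\alpha r^2$, so $\delta\le\alpha r$. Also $\int_r^s\omega t^2\dd t=r^2U(0)-\alpha r^2\delta$. Therefore
\[
r^2\int_0^d\widehat\omega\,\Big(1+\frac{\kappa\ell}{3\alpha}\Big)^2\dd\ell=\int_r^s\omega\,(t+\delta\ell)^2\dd t\le r^2U(0)-\tfrac14\alpha r^2\delta .
\]
So $\gamma$ exists, and $\gamma\ge\kappa/\alpha\ge3/r$.

As $(1+\gamma\ell/3)^2\le e^{\gamma\ell}$, we have $\Phi(d)\le0$. Thus $e^{\gamma\ell}(U-\Phi)$ is non-negative at both ends of $[0,d]$. Its derivative has the sign of
\[
\Gamma:=u^{-2}(U'+\gamma U+\omega)=z^2-2\alpha|z|+(1+\alpha\gamma)(1-u^{-2}).
\]
Since $\Gamma(s)=0$, it is enough to show that $\Gamma$ first decreases and then increases. We have
\[
\Gamma'=2|z|u^{-2}(T-1-\alpha\gamma),\qquad T:=(\alpha-|z|)\mu/|z|.
\]
The inequality $z'\ge2|z|/t$ gives $\mu'/\mu\ge-3/t$, so
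\[
\frac{T'}{T}\ge\frac{\alpha z'}{|z|(\alpha-|z|)}-\frac3t .
\]
At a point where $T'\le0$ this implies $T\le3u^2(\alpha-|z|)^2/(\alpha t)\le3\alpha/r\le\alpha\gamma$, because $u(\alpha-|z|)=\alpha u+u'$ increases to $\alpha$. Hence, once $T$ reaches $1+\alpha\gamma$, it stays above this value.
\end{proof}

\subsection{The outer boundary}\label{ssout}
For $t>s$ we use the further notation
\[
X:=tz,\qquad\eta:=t^2z'=1+(s^2-1)u^{-2},\qquad k:=\eta/X=t\mu/y .
\]
Lemmas~\ref{lemrad} and~\ref{lemray} below concern functions of one variable. They are proved in Subsection~\ref{ssode}.

\begin{lemma}\label{lemrad}
On $(s,\infty)$ the following holds.
\begin{itemize}
\item[(a)] The function $y/t$ increases. The set $\{k<1\}=\{\mu'>0\}$ is a half-line, and it contains the set $\{\mu\ge1\}$.
\item[(b)] If $\mu(t)\ge1$, then $t^2\ge8$, $u^2\ge1+t^2-s^2\ge\max(9,3t)$, $\eta\ge\frac89$, $X\ge\frac95$ and $k\le\frac59$.
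\end{itemize}
\end{lemma}

Put $m:=\mu(R)$. The construction of $v_+$ depends on the size of $m$.

\smallskip
\emph{The case $m\le1$.} Here parallel coordinates are sufficient. Keep $\alpha$ fixed, and regard $R$ and $m$ as functions of $s$ through $z(R)=\alpha$. We have $\partial_su=-s\sinh(t-s)/t$ and $t^2u^2\partial_sz=-s^2$, which gives
\[
\frac{\dd R}{\dd s}=\frac{s^2}{R^2m},\qquad\frac{\dd}{\dd s}(R^3-s^3)=3s^2\Big(\frac1m-1\Big).
\]
Whenever $s>0$ and $m\ge1$, Lemma~\ref{lemrad} gives $y(R)>Rm$. Differentiating $R^2m=u(R)^2+s^2-1$ and using $u'\le\sinh(t-s)$, we then find
\[
R^2\frac{\dd m}{\dd s}=2(y-Rm)\frac{\dd R}{\dd s}+2s-\frac{2su\sinh(R-s)}{R}\le\frac{2s}{R}(y-R)\Big(\frac sR-1\Big)<0 .
\]
So the inequality $m\le1$ persists when $s$ grows, and $R^3-s^3$ does not decrease.

Define $\tilde R\ge R$ by $4\pi\tilde R^2=\sigma(\partial K)$, and let $\tilde s\ge s$ be the corresponding parameter. Put $\tau:=\tilde R-\dist(\cdot,\partial K)$ and $v_+:=u_{\tilde s}(\max(\tau,\tilde s))$. The standard estimate for inner parallel bodies, see \cite{bfnt} or \cite[Prop.~2.7]{nine}, gives $\sigma(\{\tau=t\})\le4\pi t^2$ for a.e.\ $t>0$. By the coarea formula,
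\[
\alpha\int_{\partial K}v_+^2\,\dd\sigma-\int_KE[v_+]\,\dd x\ge|B_{\tilde R}|-|B_{\tilde s}|\ge|B_R|-|B_s| .
\]

\smallskip
\emph{The case $m>1$.} Put $\theta:=m-1$. By Lemma~\ref{lemrad} we have $\mu\le m$ on $(s,R]$ and
\begin{equation}\label{eqqR}
q(R)+1=m\big(1+2/k(R)\big)\ge\tfrac{23}5m.
\end{equation}
So there is a unique $t_*\in(s,R)$ with $q(t_*)=\frac32\theta$. Define
\[
f(t):=\begin{cases}1,&t\le s,\\ u(t),&s\le t\le R,\\ u(R)e^{\alpha(t-R)},&t\ge R,\end{cases}
\qquad
\lambda(t):=\begin{cases}0,&t\le s,\\ \frac23q(t),&s\le t\le t_*,\\ \theta,&t\ge t_*.\end{cases}
\]
From now on $\omega$ stands for $f'^2+f^2-1$, which changes nothing on $[s,R]$. Note that $\omega\ge\lambda$. For $b\ge t_*$ and $j,c\in\RR$ put
\begin{align*}
W(t,j)&:=(\omega-\lambda)j^2-\lambda't^2\big(j-\tfrac t3\big),\\
V(b,c)&:=\alpha f(b)^2(b+c)^2-\int_s^bW(t,t+c)\,\dd t .
\end{align*}
For $s<t<t_*$ one has $W=2u'^2(j-\frac23t)^2+\frac13qj^2$, so $W\ge0$ everywhere. Integration by parts gives
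\begin{equation}\label{eqV0}
V(R,0)=\tfrac13(R^3-s^3)+\tfrac13\theta R^3+\tfrac13\int_s^{t_*}\lambda't^3\,\dd t .
\end{equation}
One can think of $V(b,c)$ as the contribution of a ray which meets the level $t$ with curvature radius $t+c$ and leaves $K$ at the level $b$. The next lemma says that for every $b$ some curvature makes this contribution at least as large as in the ball, and that flat rays cause no loss.

\begin{lemma}\label{lemray}
\textup{(a)} There is a continuous function $j:[t_*,\infty)\to(0,\infty)$, whose limit at infinity lies in $(0,R)$, such that $V(b,j(b)-b)\ge V(R,0)$ for all $b\ge t_*$.

\textup{(b)} There is $\delta>0$ such that
\[
\int_a^b\big(\omega-\lambda-\tfrac16(\theta-\lambda)\big)\dd t\le\alpha f(b)^2\quad\text{for all }b\in[t_*,t_*+\delta]\text{ and }a\le b .
\]
\end{lemma}

We also need a version of the affine isoperimetric inequality with an extra term for the flat part of the boundary. Its proof follows the classical one, see \cite[Ch.~10]{schn}.

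\begin{lemma}\label{lemaff}
Let $F\subset\RR^3$ be a convex body containing a ball of radius $\ell$. Let $\mathcal K\ge0$ be a function on $\partial F$ such that the image of $\mathcal K\,\dd\sigma$ under the Gauss map is at most the area measure of $\Sph$. Then for every measurable $\chi:\partial F\to[0,1]$ and every $t>0$
\[
|F|\ge\int_{\partial F}\Big(\tfrac23t^{3/2}\chi^{3/4}\mathcal K^{1/4}+\tfrac\ell6(1-\chi)\Big)\dd\sigma-|B_t| .
\]
\end{lemma}

\begin{proof}
Place the origin at the centroid of $F$. The support function $h_F$ is then at least a quarter of the width in each direction, so $h_F\ge\ell/2$. The Blaschke--Santal\'o inequality states that $\int_{\Sph}h_F^{-3}\dd\sigma\le(4\pi)^2/(3|F|)$. See \cite{schn} for both facts. With $I:=\int_{\partial F}\chi\,h_F(\nu)\,\dd\sigma$ we have $3|F|\ge I+\frac\ell2\int_{\partial F}(1-\chi)\dd\sigma$. H\"older's inequality gives
\[
L:=\int_{\partial F}\chi^{3/4}\mathcal K^{1/4}\dd\sigma\le I^{3/4}\Big(\frac{(4\pi)^2}{3|F|}\Big)^{1/4}\le\sqrt{4\pi I},
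\]
so $I\ge L^2/(4\pi)\ge2t^{3/2}L-4\pi t^3$.
\end{proof}

\emph{Step 1: the test function.} Let $\phi(b):=\min\big(1,(b-t_*)_+/\delta\big)$. Let $w:=\phi/j^2$ on $[t_*,\infty)$ and $w:=0$ elsewhere, and let $\mathcal F(b):=\int_{-\infty}^bw$. For $h\in C(\Sph)$ put
\[
\tau_h(x):=\max_{e\in\Sph}\big(x\cdot e-h(e)\big),\qquad\mathcal I(h):=\int_{\partial K}\mathcal F(\tau_h)\,\dd\sigma+\int_{\Sph}h\,\dd\sigma .
\]
Replacing $h$ by $e\mapsto\max_{x\in\overline K}(x\cdot e-\tau_h(x))$ does not increase $h$ and does not change $\tau_h$ on $\overline K$. So we may restrict $\mathcal I$ to functions with a fixed Lipschitz constant. There it is coercive, because $w(\infty)\,\sigma(\partial K)>R^{-2}\sigma(\partial K)\ge4\pi$. Let $h$ be a minimizer, and define
\[
\tau:=\tau_h,\qquad t_0:=\min\tau,\qquad F_t:=\{\tau\le t\},\qquad v_+:=f(\tau).
\]
Let $\Gamma\subset\partial K$ be the set where the convex function $\tau$ is differentiable. Varying $h$ by constants and by continuous functions $\chi\ge0$, we obtain
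\begin{equation}\label{eqEL}
\int_{\partial K}w(\tau)\,\dd\sigma=4\pi,\qquad\int_\Gamma\chi(\nabla\tau)\,w(\tau)\,\dd\sigma\le\int_{\Sph}\chi\,\dd\sigma .
\end{equation}
Furthermore $h+t_*\le h_K$. Indeed, near a point where this fails we could lower $h$ without changing the first term of $\mathcal I$. Consequently $\tau\ge t_*$ on $\partial K$, and $F_t\subset K$ for $t<t_*$.

\smallskip
\emph{Step 2: decomposition into rays.} Fix $T>\max_{\overline K}\tau$. On $F_T$ we have $\tau=T-\dist(\cdot,\partial F_T)$, and outside $F_T$ we redefine $\tau$ as $T+\dist(\cdot,F_T)$. The convex surface $\Sigma:=\{\tau=T+1\}$ is of class $C^{1,1}$. Let $n$ be its outer normal and $\kappa_1,\kappa_2\ge0$ its principal curvatures, which are defined a.e. For $p\in\Sigma$ put
\[
x_t(p):=p-(T+1-t)\,n(p),\qquad a(p):=\inf\{t:\tau(x_t(p))=t\}.
\]
The rays $\{x_t(p):t>a(p)\}$ are disjoint, they cover $\RR^3$ up to a null set, and on them $\tau$ is differentiable with $\nabla\tau=n(p)$. The Jacobian of $x_t$ is $J_t=\prod_i\big(1-(T+1-t)\kappa_i\big)$, and its factors are positive for $t>a(p)$. The geometric mean is superadditive, so
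\begin{equation}\label{eqJ}
\sqrt{J_t}\le\sqrt{J_b}-(b-t)\sqrt{\kappa_1\kappa_2}\quad\text{for }a(p)<t<b .
\end{equation}

Let $\Sigma'$ be the set of those $p$ whose ray meets $K$. Such a ray leaves $K$ transversally at a level $b(p)$, which is locally Lipschitz in $p$ because $K$ is convex. The exit map $p\mapsto x_{b(p)}(p)\in\Gamma$ is injective, and its Jacobian satisfies $\mathcal J\ge J_{b(p)}$. For a compact set $C\subset\Sigma'$, the inequality in \eqref{eqEL} gives
\[
\int_Cw(b)\,\mathcal J\,\dd\sigma\le\sigma\big(n(C)\big)\le\int_C\kappa_1\kappa_2\,\dd\sigma .
\]
Hence $w(b)\mathcal J\le\kappa_1\kappa_2$ a.e.\ on $\Sigma'$.

For $x\in\partial K$ write $b=\tau(x)$, and let $w,\phi,j$ and $c:=j-b$ be evaluated at $b$. If $x$ is the exit point of $p\in\Sigma'$ and $a(p)<t<b$, put $\rho_t(x):=J_t(p)/\mathcal J(p)$. In all other cases put $\rho_t(x):=0$. For a.e.\ $x$ the function $t\mapsto\rho_t$ is non-decreasing on $(-\infty,b)$ and vanishes for $t\le t_0$. By \eqref{eqJ}, the inequality $\sqrt\phi\ge\phi$ and convexity,
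\[
\rho_t\le\big(1-(b-t)\sqrt w\,\big)_+^2\le\Big(1-\phi\,\frac{b-t}{j}\Big)_+^2\le1-\phi+w\,(t+c)_+^2 .
\]
We can therefore write
\[
\rho_t=\rho^\flat_t+w\,i_t^2,\qquad\rho_t^\flat:=\min(\rho_t,1-\phi),\qquad0\le i_t\le(t+c)_+ .
\]

\emph{Step 3: the estimate.} Since $\omega\ge\lambda$, the area formula gives
\begin{equation}\label{eqen}
\int_K(\omega-\lambda)(\tau)\,\dd x\le\int_{\partial K}\int_{-\infty}^b(\omega-\lambda)\,\rho_t\,\dd t\,\dd\sigma .
\end{equation}
For a.e.\ $t\in(t_0,t_*)$ the rays carry the area measure of $\partial F_t$ to the measure $\rho_t\,\dd\sigma$ on $\partial K$, and $F_t$ contains a ball of radius $t-t_0$. By \eqref{eqEL} we may apply Lemma~\ref{lemaff} with $\mathcal K=w/\rho_t$ and $\chi=w\,i_t^2/\rho_t$. This gives
\begin{equation}\label{eqvol}
|F_t|+|B_t|\ge\int_{\partial K}\Big(\tfrac23t^{3/2}\,w\,i_t^{3/2}+\tfrac16(t-t_0)\rho_t^\flat\Big)\dd\sigma
\end{equation}
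for a.e.\ $t\in(s,t_*)$, the case $t\le t_0$ being trivial.

The expression $(\omega-\lambda)i^2-\frac23\lambda't^{3/2}i^{3/2}$ is convex in $i^2$ and vanishes at $i=0$. It is at most $W(t,i)$, because $\frac23i^{3/2}\ge t^{1/2}(i-t/3)$. As $W\ge0$, it follows that
\begin{equation}\label{eqcurved}
(\omega-\lambda)i_t^2-\tfrac23\lambda't^{3/2}i_t^{3/2}\le W(t,t+c)\quad\text{for }s<t<b.
\end{equation}
The function $t\mapsto\rho^\flat_t$ is a superposition, of total mass at most $1-\phi$, of indicator functions of intervals $(a,b)$ with $a\ge t_0$. For these we have $\int_a^b(t-t_0)\lambda'\,\dd t\ge\int_a^b(\theta-\lambda)\,\dd t$. So Lemma~\ref{lemray}(b) yields
\begin{equation}\label{eqflat}
\int_{-\infty}^b\big(\omega-\lambda-\tfrac16(t-t_0)\lambda'\big)\rho_t^\flat\,\dd t\le(1-\phi)\,\alpha f(b)^2 .
\end{equation}
Finally, $E[v_+]=\omega(\tau)$ and $\int_K(\theta-\lambda(\tau))\dd x=\int_s^{t_*}\lambda'|F_t|\,\dd t$. Combining \eqref{eqen}--\eqref{eqflat}, we get
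\[
\alpha\int_{\partial K}v_+^2\,\dd\sigma-\int_KE[v_+]\,\dd x+\theta|K|\ge\int_{\partial K}w\,V(b,c)\,\dd\sigma-\int_s^{t_*}\lambda'|B_t|\,\dd t .
\]
By Lemma~\ref{lemray}(a), \eqref{eqEL} and \eqref{eqV0}, the right-hand side is at least $|B_R|-|B_s|+\theta|B_R|$. Since $|K|=|B_R|$, Proposition~\ref{propout} follows.

\subsection{One-dimensional estimates}\label{ssode}

\begin{proof}[Proof of Lemma~\ref{lemrad}]
(a) The function $u'^2+u^2=t^{-2}(t^2y)'$ increases. Hence $3y/t<u'^2+u^2$, which means $(y/t)'>0$. Then $t^3\mu'=2t^2(y/t-\mu)$ has the positive derivative $2t^2(y/t)'$. As $\mu(s+)\le1$ and $\mu(\infty)=\infty$, the claim follows.

(b) The condition $\mu\ge1$ means $u^2\ge1+t^2-s^2$. The equation for $z$ can be written as $(1+X)^2=t^2+1-\eta$.

Let $s\le1$ and $t_1:=\sqrt{8+s^2}\le\sqrt8+s^2/4$. As $\log(1+s)\le s-s^2/4$,
\[
u(t_1)\le\frac{(1+s)e^{t_1-s}}{2t_1}\le\frac{e^{\sqrt8}}{2\sqrt8}<3 .
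\]
So $\mu(t_1)<1$, and $t>t_1$ by (a). Hence $1+t^2-s^2\ge\max(9,t^2)\ge3t$. Also $\eta\le1$, so $X\ge t-1\ge\frac95$ and $k\le\frac59$.

Let $s\ge1$ and $t_1:=s+2$. Then $u(t_1)\le(1-1/t_1)\cosh2$, so
\[
u(t_1)^2\le\tfrac14(t_1-1)\cosh^22<4t_1-3=1+t_1^2-s^2 .
\]
Again $t>t_1$, and $1+t^2-s^2\ge4t-3\ge3t\ge9$. Moreover $0\le\eta-1\le(s-1)/4$, so $t\ge4\eta-1$ and $(1+X)^2\ge(4\eta-1)^2+1-\eta\ge(1+2\eta)^2$. Thus $X\ge2\eta\ge2$.

In both cases $\eta\ge1-u^{-2}\ge\frac89$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemray}]
On $[s,R]$ define
\[
g:=\tfrac12(q-\lambda),\quad Y:=\alpha u^2-y,\quad N:=\alpha u^2-tg,\quad S(t):=\int_s^t(\omega-\lambda)-y(t).
\]
Then $S'=2g-\mu=2y/t-1-\lambda$. Lemma~\ref{lemrad}(a) gives $\mu-1\le y/t$ and $\mu\le m$, and hence
\begin{equation}\label{eqg}
\begin{aligned}
tg'&=\tfrac23u'^2,&\quad&0<tg\le\tfrac12y&\quad&\text{on }(s,t_*),\\
tg'&=2u'^2,&&0<tg\le y&&\text{on }(t_*,R).
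\end{aligned}
\end{equation}
In particular $N\ge Y>0$ on $[t_*,R)$, while $N(R)=Y(R)=0$.

\smallskip
\emph{Step 1: if $S(t)>0$, then $\mu(t)>\frac12$ and $\eta(t)>\frac12$.} The increasing function $2y/t-1$ has a positive integral from $s$ to the given point, hence so has $2y-t$. This means $u^2-1>\frac12(t^2-s^2)$, and $\mu>\frac12$ follows. From $z\le t/3$ we get $\log u^2\le\frac13(t^2-s^2)<\frac23(u^2-1)$. This forces $u^2>2$, so $\eta\ge1-u^{-2}>\frac12$.

\smallskip
\emph{Step 2: on $(s,R]$ we have}
\begin{equation}\label{eqS}
(1+\eta)S\le tg,\qquad XS\le tg .
\end{equation}
The function $D:=tg-(1+\eta)S$ is positive near $s$, where $S<0$. Suppose that it has a first zero. There $S>0$, so $\eta>\frac12$. Taking left derivatives, write $tg'=2\beta u'^2$ and $tg=\gamma y$. Since $\eta'=-2z(\eta-1)$, at this zero
\[
\frac{t^2D'}{u^2}=2\beta X^2+\eta(1+\eta)-\gamma\Big((1+2\eta)X-\frac{2(\eta-1)}{1+\eta}X^2\Big).
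\]
The right-hand side is affine in $\gamma$ and positive for $\gamma=0$. For $(\beta,\gamma)=(1,1)$ and $(\beta,\gamma)=(\frac13,\frac12)$ it is at least
\[
\frac{4\gamma^2\eta}{1+\eta}X^2-\gamma(1+2\eta)X+\eta(1+\eta)\ge\gamma(2\eta-1)X>0 .
\]
By \eqref{eqg} we conclude that $D'>0$ at the first zero, which is impossible. This proves the first inequality, and it shows that $S\le tg$. The derivative of $g-zS$ equals $z\big(\frac13(2\mu+1)-\mu S/y\big)$ on $(s,t_*)$ and $z(m-\mu S/y)$ on $(t_*,R)$. Both are non-negative by \eqref{eqg}, which gives the second inequality.

\smallskip
\emph{Step 3: if $b\in[t_*,R)$ and $S(b)>0$, then $XY\le\eta N$ at $b$.} We must show that $D:=kN-Y\ge0$ at $b$, which is clear if $k(b)\ge1$. Otherwise $k<1$ and $\mu>\frac12$ on $[b,R]$. There $k\ge3\mu u^{-2}$, so $\eta\ge1-u^{-2}\ge1-\frac23k$. From
\[
Y'=2zY-\mu,\qquad N'=2zY-g,\qquad tk'=2-k-k^2-2\eta
\]
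we compute
\[
tD'=\big(2X(1-k)+k\big)D-2N\big(\eta(2-k)-1+k^2\big).
\]
The last bracket is at least $1-\frac73k+\frac53k^2>0$. As $D(R)=0$, we get $D\ge0$ on $[b,R]$.

\smallskip
\emph{Step 4: proof of \textup{(a)} for $b\le R$.} We have $\partial_jW(t,t)=(2t^2g)'$. With $M:=S-Y$ and $\Delta(b):=V(R,0)-V(b,0)$ it follows that
\begin{align*}
V(b,c)-V(R,0)&=-\Delta+2bNc-Mc^2,\\
\partial_bV(b,c)&=2(b+c)\big(N+bg-(b+c)(g-zY)\big),
\end{align*}
where all functions are taken at $b$. In particular $\Delta'=-2b(N+XY)$, so $\Delta>0$ on $[t_*,R)$ and $\Delta=O((R-b)^2)$.

On the part of $[t_*,R)$ where $M>0$, the maximum of the first expression over $c$ is $V^*:=b^2N^2/M-\Delta$, attained at $c=bN/M$. By Step~3, \eqref{eqS} and $M+Y=S$,
\begin{align*}
\frac{\dd V^*}{\dd b}&=-\frac{2(b+c)}{M}\big(bgN-NM-XYM-XYN\big)\\
&\le-\frac{2(b+c)N}{M}\big(bg-(1+\eta)M-XY\big)\le0 .
\end{align*}
The right end of a component of this set is either $R$, where $\Delta\to0$, or a zero of $M$, where $V^*\to+\infty$. So $V^*\ge0$, and $M\Delta\le b^2N^2$ on all of $[t_*,R)$. We take $j(b):=b+\Delta/(bN)$, for which
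\[
V(b,j(b)-b)-V(R,0)=\Delta\Big(1-\frac{M\Delta}{b^2N^2}\Big)\ge0 .
\]
As $N'(R)=-g(R)<0$, we have $j(b)\to R$ as $b\to R$.

\smallskip
\emph{Step 5: proof of \textup{(a)} for $b\ge R$.} Here $k,\eta,X$ denote the values at $R$, so that $1-\alpha^2=\alpha(2+k)/R$ and $m=\alpha k\,u(R)^2/R$. Put $\xi:=u(R)^2/f(b)^2\in(0,1]$ and
\[
j(b):=\frac{2R}{2+k(1-\xi)},\qquad c(b):=j(b)-b .
\]
Then $j(R)=R$, $0<j(\infty)<R$ and $-1-\eta\xi\le c'\le-1$. A direct computation gives
\[
\partial_bV(b,c)=2\alpha f(b)^2(b+c)\Big(1-\frac{b+c}{j(b)}\Big).
\]
Hence $\partial_bV=0$ and $\partial_b\partial_cV=-2\alpha f^2$ along $c=c(b)$. By \eqref{eqS} and $Rg(R)=\alpha u(R)^2$,
\[
-\tfrac12\partial_c^2V=S(R)+\int_R^b\big((1-\alpha^2)f^2-m\big)\dd t\le\alpha f(b)^2\Big(\frac{\xi}{1+\eta}+\frac{2+k}{2X}(1-\xi)\Big).
\]
Therefore
\[
\frac{\dd}{\dd b}\,\partial_cV(b,c(b))\le2\alpha f^2(1-\xi)\Big(\frac{2+k}{2X}(1+\eta\xi)-1-\frac{\eta\xi}{1+\eta}\Big).
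\]
The last bracket is affine in $\xi$. By Lemma~\ref{lemrad}(b) it is at most $\frac{23}{18}\cdot\frac59-1<0$ for $\xi=0$, and at most $\frac{23}{18}\cdot\frac{10}9-\frac{25}{17}<0$ for $\xi=1$. Since $\partial_cV(R,0)=0$, we get $\partial_cV(b,c(b))\le0$. So $V(b,c(b))$ does not decrease, and (a) is proved.

\smallskip
\emph{Step 6: proof of \textup{(b)}.} The integrand is negative below $s$. By continuity it is therefore enough to prove the strict inequality for $b=t_*$ and $a\in[s,t_*]$. Write $t=t_*$. Using $\omega=y'+q-\mu$ and $(t(\mu-1))'=q-2\mu$, we find that nine times the difference of the two sides equals
\[
\Psi:=9Y(t)+(t-a)q(t)-4t\big(\mu(t)-1\big)+\int_s^a\big(14u'^2+4(u^2-1)\big)+\int_s^t\mu .
\]
This is positive if $\mu(t)\le1$. Otherwise Lemma~\ref{lemrad}(b) applies on $[t,R]$. Put $\xi:=u(a)/u(t)$ and $\varepsilon:=1/u(t)$. We estimate the first four terms in turn.

The logarithmic derivative of $q+1=u^2(1-z^2)$ is at most $2$, and $q(R)+1\ge3(q(t)+1)$ by \eqref{eqqR}. So $R-t\ge\frac12$, and
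\[
9Y(t)=9u(t)^2\int_t^Rz'\ge\frac{4u(t)^2}{t(t+\frac12)}\ge\frac{3u(t)^2}{t^2}.
\]
As $q(t)\ge2y(t)/t$ and $(t-a)z(t)\ge-\log\xi$, the second term is at least $-t^{-1}u(t)^2\log\xi^2$. For the third we use $t^2(\mu-1)\le u^2-3t$. In the fourth the integrand is at least $14u'(u-1)$, so the integral is at least $7(u(a)-1)^2$. Altogether,
\begin{align*}
\frac{t\,\Psi}{u(t)^2}&\ge\frac3t-\log\xi^2-4+t\big(12\varepsilon^2+7(\xi-\varepsilon)^2\big)\ge\frac3t-4+4t\xi^2-\log\xi^2\\
&\ge\frac3t-3+\log(4t)\ge\log12-2>0.\qedhere
\end{align*}
\end{proof}

\subsection{The case of equality}
Suppose that $\Lambda(\Omega,\alpha)=-1$. Then \eqref{eqsum} is an equality, so $v$ is a ground state. In particular $v$ is analytic and $\Delta v=v$ in $\Omega$. Also $E[v]=E[v_+]+E[v_-]$ a.e.\ in $\Omega$, so $v=v_+$ wherever $v_+>1$, and this includes a neighborhood of $\partial K$ in $\Omega$. There $v$ is a function of $\tau$ with $|\nabla\tau|=1$. Where $\tau$ is smooth, the last identity implies
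\begin{equation}\label{eqboch}
|D^2\tau|^2=-\nabla\tau\cdot\nabla\Delta\tau .
\end{equation}

Let $m>1$. On an open set where $\tau>R$ we would have $\Delta\tau=(1-\alpha^2)/\alpha$, which contradicts \eqref{eqboch}. So on some ball in $\Omega$ we have $s<\tau<R$ and $v=u(\tau)$, and hence $\Delta\tau=2/\tau$. By \eqref{eqboch} the eigenvalues of $D^2\tau$ are $0,1/\tau,1/\tau$. Thus $D^2(\tau^2)=2I$, and after a translation $\tau=|x|$ on this ball. By analyticity, $v=u(|x|)$ in $\Omega\setminus\{0\}$. The Robin condition then forces $|z(|x|)|\ge\alpha$ a.e.\ on $\partial\Omega$, so $\partial\Omega$ does not meet $A_{r,R}$. Therefore $A_{r,R}\subset\Omega$, and the two sets coincide because their volumes agree.

If $m\le1$, the same argument applied to $u_{\tilde s}$ shows that $\Omega$ contains a shell of outer radius $\tilde R$. Then $K$ contains a ball of radius $\tilde R$, so $\tilde R=R$, and we conclude as before. Theorem~\ref{thm1} is proved.

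\section{More on non-convex outer boundaries}\label{secmore}

Proposition~\ref{propin} does not involve the outer boundary at all. Combined with the least-perimeter enclosures of \cite{nine}, it gives a sharp bound for arbitrary domains.

\begin{prop}\label{proparea}
Let $\Omega=D\setminus\overline H$, where $D,H\subset\RR^3$ are bounded Lipschitz open sets with $\overline H\subset D$. If $\sigma(\partial D)\le4\pi R^2$ and $|H|=|B_r|$, then $\Lambda(\Omega,\alpha)\le\Lambda(A_{r,R},\alpha)$ for all $\alpha>0$.
\end{prop}

\begin{proof}
We use the normalization of Subsection~\ref{ssred}. By \cite[Props.~2.4 and~2.7]{nine} there is a bounded open set $D^*\supset D$ whose perimeter $4\pi R_*^2$ is the least among all bounded sets containing $D$. Moreover, with $d:=\dist(\cdot,\RR^3\setminus D^*)$, the perimeter of $\{d>\ell\}$ is at most $4\pi(R_*-\ell)_+^2$.

Put $\kappa:=R_*/R\le1$ and $v_+:=u(\max(R-d,s))$. We have $(R_*-\ell)_+\le\kappa(R-\ell)$ for $0\le\ell\le R$, and $|D^*|\le\kappa^3|B_R|$. The coarea formula gives
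\[
\int_{D^*}\big(|\nabla v_+|^2+v_+^2\big)\dd x-4\pi R_*^2\,\alpha u(R)^2\le|D^*|-\kappa^2\big(|B_R|-|B_s|\big)\le|B_s| .
\]
As in \cite{nine}, comparison of $D^*$ with $D\cup\{d>\ell\}$ shows that
\[
\sigma\big(\partial D\cap\{d\le\ell\}\big)+\sigma\big(\{d=\ell\}\setminus D\big)\ge4\pi R_*^2\quad\text{for all }\ell>0.
\]
Integrating over the levels of $v_+^2$, we obtain
\[
\int_{\partial D}v_+^2\,\dd\sigma+\int_{D^*\setminus D}|\nabla v_+^2|\,\dd x\ge4\pi R_*^2\,u(R)^2 .
\]
Since $\alpha|\nabla v_+^2|\le|\nabla v_+|^2+v_+^2$, it follows that
\[
\alpha\int_{\partial D}v_+^2\,\dd\sigma-\int_DE[v_+]\,\dd x\ge|D|-|B_s| .
\]
Using this in place of Proposition~\ref{propout}, we see that the left-hand side of \eqref{eqsum} is again non-positive.
\end{proof}

By the cavities of a domain $\Omega$ we mean the bounded components of $\RR^3\setminus\overline\Omega$. For zero cavity volume, the next statement is the three-dimensional case of the perimeter inequality of \cite{nine}.

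\begin{corol}
For every $\alpha>0$, among all bounded Lipschitz domains in $\RR^3$ with given surface area and given total volume of cavities, the concentric spherical shell maximizes $\Lambda(\cdot,\alpha)$.
\end{corol}

\begin{proof}
Let $H$ be the union of the cavities, $D:=\Omega\cup\overline H$, $|H|=|B_r|$ and $\sigma(\partial\Omega)=4\pi(r^2+R^2)$. The isoperimetric inequality for $H$ gives $\sigma(\partial D)\le4\pi R^2$, so Proposition~\ref{proparea} applies.
\end{proof}

\end{document}
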